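\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}

\begin{document}

\title[Mordell--Weil ranks of elliptic Calabi--Yau varieties]{A dimension-free bound for the Mordell--Weil rank of elliptic Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
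We prove that the Mordell--Weil group of an elliptic Calabi--Yau manifold has rank at most $38$, whatever its dimension.
The same bound holds for genus one fibrations on rationally connected varieties and, outside the product-type case, on klt varieties with nef anticanonical class.
In particular, the conjectured linear bound on the rank holds in every dimension.
The proof combines a bend and break theorem for Weierstrass models with a lower bound on the variation of Hodge structure in a family of elliptic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

The rational sections of an elliptic fibration form an abelian group, the Mordell--Weil group, whose rank is hard to control.
For elliptic surfaces over $\pp^1_\cc$, ranks as large as $68$ occur, and it is a classical question whether there is any upper bound, see~\cite[Chapter~13]{SS19}.
The picture changes when the canonical class is trivial: an elliptic K3 surface has rank at most $18$, and this value is attained,~\cite{Cox82}.

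It is natural to ask what replaces the number $18$ for Calabi--Yau manifolds of dimension $n\geq 3$.
In this paper a Calabi--Yau manifold is a simply connected smooth complex projective variety with trivial canonical bundle.
The question is also of interest in F-theory, where the rank counts the abelian factors of the gauge group, see~\cite{LW19}.

Boundedness theorems for elliptic Calabi--Yau varieties,~\cite{Gro94, BDCS24, EFG25}, give a bound for each $n$, but not an explicit one.
Grassi, Miranda, Paranjape, Srinivas and Weigand~\cite{GMP26} obtained explicit bounds by restricting the fibration to suitable rational curves in the base.
Their bounds are $28$ for threefolds and, under additional hypotheses, $38$ for fourfolds.
They conjecture that a bound of the same linear shape, $10n-2$, holds in every dimension.

Our main result shows that the rank does not grow with the dimension at all.
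We need neither a section nor a morphism.
A \emph{genus one fibration} is a dominant rational map $X\dashrightarrow B$ such that $\cc(X)$ is the function field of a smooth geometrically connected curve of genus one over $K=\cc(B)$.
If $E$ is the Jacobian of this curve, we set $\MW(X/B):=E(K)$.
When there is a rational section, this is the group of rational sections.
The fibration is \emph{constant} if $E$ is the base change of an elliptic curve over $\cc$.
Otherwise $\MW(X/B)$ is finitely generated,~\cite{LN59}.

\begin{theorem}\label{cy.thm}
Let $X$ be a Calabi--Yau manifold of any dimension, and let $X\dashrightarrow B$ be a genus one fibration.
Then $\rk\MW(X/B)\leq 38$.
\end{theorem}

We do not claim that $38$ is optimal. K3 surfaces show that the optimal constant is at least $18$.

Theorem~\ref{cy.thm} is a special case of the next result. For $n\geq 2$, set
\[
R(n):=\max_{1\leq d\leq n-1}\big(8+d(11-d)\big).
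\]
Thus $R(n)=18,\,26,\,32,\,36$ for $n=2,\,3,\,4,\,5$, and $R(n)=38$ for all $n\geq 6$.

\begin{theorem}\label{main}
Let $X$ be a projective variety of dimension $n\geq 2$, and let $X\dashrightarrow B$ be a genus one fibration. Assume that either
\begin{enumerate}
\item $X$ is rationally connected, or
\item $X$ is klt, $-K_X$ is nef, and the fibration is not of product type.
\end{enumerate}
Then $\rk\MW(X/B)\leq R(n)\leq 38$.
Moreover, if the rank is positive, then $E$ and all of its $K$-points are defined over a subfield of $K$ of transcendence degree at most $10$ over $\cc$.
\end{theorem}

A fibration is of product type if $E$ becomes constant on a finite cover of $X$ which is \'etale in codimension one, see Definition~\ref{product.def}.
This case has to be excluded, by Example~\ref{product.ex}.
It can be treated directly, and the conjectured linear bound follows with no assumption on the base.

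\begin{corollary}\label{linear.cor}
Let $X$ be a projective klt variety of dimension $n\geq 2$ with $-K_X$ nef, and let $X\dashrightarrow B$ be a non-constant genus one fibration. Then
\[
\rk\MW(X/B)\leq\max\{R(n),\,2n-2\}\leq 10n-2 .
\]
The second inequality is strict for $n\geq 3$.
\end{corollary}

Since torsion is easy to bound, we also obtain a finiteness statement for all dimensions at once.

\begin{corollary}\label{finite.cor}
Up to isomorphism, only finitely many groups occur as $\MW(X/B)$, where $X$ ranges over the Calabi--Yau manifolds and the rationally connected varieties of all dimensions.
\end{corollary}

\subsection{Strategy of the proof}
As in~\cite{GMP26}, we restrict the fibration to a rational curve and use the Hodge theory of the resulting elliptic surface.
There are three steps.

First, we discard the base $B$.
The curve $E$ and its $K$-points descend to a smallest subfield $K_0\subset K$, and we work on a smooth model $Z$ of $K_0$, of dimension $d\leq n-1$.
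The Weierstrass model over $Z$ need not be Calabi--Yau, but it is dominated by $X$.
This is enough to cover $Z$ by curves $C$ with $K_Z\cdot C<0$ and $(K_Z+L)\cdot C\leq 0$, where $L$ is the fundamental line bundle of the Weierstrass model.

The second step replaces these curves by rational ones.
A rational curve $\rho$ in $Z$ which is not contained in the discriminant gives an elliptic surface over $\pp^1$.
We call its holomorphic Euler characteristic the \emph{height} $\chi(\rho)$, see \S~\ref{weierstrass.sec}.

\begin{theorem}\label{bb.thm}
Let $Z$ be a smooth projective variety of dimension $d$, with a very ample divisor $H$ and Weierstrass data $(L,f,g)$ of discriminant $D$.
Let $\nu\colon C\to Z$ be a morphism from a smooth projective curve, and let $c$ be a positive integer such that
\[
K_Z\cdot C<0\qquad\text{and}\qquad (d+1)\,L\cdot C\leq c\,(-K_Z\cdot C).
\]
Let $V\subset Z$ be a closed subset which contains $D$ and does not contain $\nu(C)$.
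Then there is a non-constant morphism $\rho\colon\pp^1\to Z$ such that
\begin{enumerate}
\item $\rho(\pp^1)\not\subset V$,
\item $\chi(\rho)\leq c$, and
\item $\deg\rho^*H\leq 2(d+1)(12c+1)\,(H\cdot C)/(-K_Z\cdot C)$.
\end{enumerate}
\end{theorem}

The theorem of Miyaoka and Mori~\cite{MM86} bounds the degree of a rational curve with respect to a nef divisor.
Jovanovic, Lehmann and Riedl~\cite{JLR25} obtained the optimal factor $d+1$ in that theorem by breaking a curve at many points simultaneously, and we use their idea.
Their statement does not apply here, because $L$ need not be nef.
We bound the height instead by counting zeros of a section of $12L$ near each breaking point.

Theorem~\ref{bb.thm} covers $Z$ by rational curves of height $\chi\leq d+1$.
The classical estimate $10\chi-2$ for the rank would then give the linear bound.
The third step improves this estimate, using the minimality of $K_0$.

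\begin{theorem}\label{hodge.thm}
Let $E$ be a non-constant elliptic curve over $K=\cc(B)$ of rank $r\geq 1$.
Let $Z$ be a smooth projective model of the field $K_0$ of \S~\ref{field.sec}, and let $d=\dim Z$.
Assume that there are a variety $M$ and a dominant morphism $\pp^1\times M\to Z$ whose members are non-constant rational curves, not contained in the discriminant, of height $\chi$.
Then $\chi\geq 1$ and
\[
r\leq 10\chi-2-(d-1)(\chi-1)=8+(11-d)(\chi-1).
\]
\end{theorem}

Thus a larger $d$ gives curves of larger height, but it also gives a larger correction term, and the bound stops growing at $d=5$.
The correction comes from the derivative of the period map, which was used to study Noether--Lefschetz loci of elliptic surfaces in~\cite{Cox90, Klo07}.
What we show is that, for the families at hand, the map $T\otimes H^{2,0}\to H^{1,1}$ is injective on the whole tensor product.

The following example shows that no dimension-free bound holds for fibrations of product type.

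\begin{example}\label{product.ex}
Let $E_0$ be the elliptic curve with an automorphism of order $3$, and let $n$ be a positive multiple of $3$.
The quotient $X=E_0^n/\mu_3$ by the diagonal action has canonical singularities and $K_X\sim 0$.
It has a non-constant elliptic fibration over $B=E_0^{n-1}/\mu_3$.
Every homomorphism $E_0^{n-1}\to E_0$ defines a section, and these form a group of rank $2n-2$.
In particular, the first inequality of Corollary~\ref{linear.cor} is sharp for every multiple $n\geq 21$ of $3$.
\end{example}

In \S~\ref{prelim.sec} we fix notation and recall the results that we use.
Theorem~\ref{bb.thm} is proved in \S~\ref{bb.sec} and Theorem~\ref{hodge.thm} in \S~\ref{hodge.sec}.
The remaining theorems and the corollaries are deduced in \S~\ref{proofs.sec} and \S~\ref{cor.sec}.

\section{Preliminaries}\label{prelim.sec}

Varieties are irreducible and, except in \S~\ref{bb.sec}, defined over $\cc$.
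We write $q(X)$ for the irregularity of a smooth projective model of $X$.

\subsection{Weierstrass models}\label{weierstrass.sec}
Let $Z$ be a smooth projective variety over an algebraically closed field $k$ of characteristic different from $2$ and $3$.
\emph{Weierstrass data} on $Z$ consist of a divisor $L$ and sections $f\in H^0(Z,4L)$, $g\in H^0(Z,6L)$ with $4f^3+27g^2\neq 0$.
The zero divisor $D\sim 12L$ of the last section is the \emph{discriminant}.
The equation $y^2=x^3+fx+g$ defines a hypersurface $W$ in a $\pp^2$-bundle over $Z$.
The projection $\pi\colon W\to Z$ is smooth over $Z\setminus D$, and $K_W\sim\pi^*(K_Z+L)$.

Given an elliptic curve $y^2=x^3+fx+g$ over $k(Z)$, there is a smallest divisor $L$ such that $f\in H^0(Z,4L)$ and $g\in H^0(Z,6L)$.
The resulting data are called \emph{minimal}.
On a higher smooth model of $Z$, the minimal discriminant is supported in the preimage of $D$.
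Hence, over $\cc$, we can always choose $Z$ so that $D$ has simple normal crossing support.

\begin{theorem}\cite[Corollary~2.4]{Nak88}\label{nakayama.thm}
Let $(L,f,g)$ be minimal Weierstrass data on a smooth complex variety, whose discriminant has normal crossing support.
Then $W$ has rational Gorenstein, hence canonical, singularities.
\end{theorem}

\begin{definition}\label{height.def}
Let $\rho\colon\pp^1\to Z$ be a morphism whose image is not contained in $D$, and let $E_\rho$ be the generic fibre of $W\times_Z\pp^1\to\pp^1$.
It is an elliptic curve over $k(\pp^1)=k(w)$.
The \emph{height} $\chi(\rho)$ is the least integer $\chi\geq 0$ such that $E_\rho$ has an equation $y^2=x^3+a(w)x+b(w)$ with $a,b\in k[w]$, $\deg a\leq 4\chi$ and $\deg b\leq 6\chi$.
\end{definition}

Let $k=\cc$, and let $S\to\pp^1$ be the relatively minimal elliptic surface with generic fibre $E_\rho$.
We use the following standard facts, see~\cite[Chapters~5--6]{SS19}.
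The height is $\chi=\chi(\oo_S)$, and $K_S$ is the pullback of $\oo_{\pp^1}(\chi-2)$.
If $\chi\geq 1$, then
\begin{equation}\label{hodge.numbers}
h^{2,0}(S)=\chi-1,\qquad h^{1,1}(S)=10\chi .
\end{equation}
In this case, by the Shioda--Tate theorem, a fibre, the zero section and any $r$ independent sections span a subspace of $H^{1,1}(S)$ of dimension $r+2$.

\subsection{The field of definition of the Mordell--Weil group}\label{field.sec}
Let $A$ be a local $\cc$-algebra, let $E$ be an elliptic curve over $A$, and let $Q\in E(A)$.
An equation $y^2=x^3+fx+g$ for $E$ is \emph{normalized at $Q$} if $x(Q)=y(Q)$ is a unit of $A$.

\begin{lemma}\label{normal.lem}
Let $(E,Q)$ and $(E',Q')$ be given by normalized equations over $A$.
An isomorphism of elliptic curves $E\to E'$ which sends $Q$ to $Q'$ is the identity in the coordinates $x,y$.
In particular, the two equations coincide.
\end{lemma}

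\begin{proof}
As $6$ is invertible, the isomorphism has the form $(x,y)\mapsto(\lambda^2x,\lambda^3y)$ for a unit $\lambda$, see~\cite[\S~2.2]{KM85}.
Evaluating at $Q$ gives $\lambda^2=\lambda^3$.
\end{proof}

Now let $E$ be a non-constant elliptic curve over $K=\cc(B)$, of rank $r\geq 1$.
Start from any equation $y^2=x^3+fx+g$.
Only finitely many points satisfy $xy=0$, so there is a point $P_1$ of infinite order with $x(P_1)y(P_1)\neq 0$.
Rescaling by $\lambda=x(P_1)/y(P_1)$, we normalize the equation at $P_1$.
Complete $P_1$ to a set of non-zero generators $P_1,\dots,P_s$ of $E(K)$, with $P_1,\dots,P_r$ independent, and set
\[
K_0:=\cc\big(f,\,g,\,x(P_1),\,y(P_1),\dots,x(P_s),\,y(P_s)\big)\subset K .
\]
The equation defines an elliptic curve over $K_0$, again denoted by $E$, and $E(K_0)=E(K)$.
Let $d$ be the transcendence degree of $K_0$ over $\cc$. Then
\begin{equation}\label{d.bound}
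1\leq d\leq\min\{\dim B,\ r+1\}.
\end{equation}
Indeed, $d\geq 1$ since $E$ is non-constant.
The normalization gives $g\in\cc(f,x(P_1))$, and every $P_i$ has a positive multiple in the group generated by $P_1,\dots,P_r$.
Hence $K_0$ is algebraic over $\cc(f,x(P_1),\dots,x(P_r))$.

A smooth projective model of $K_0$ is always given the minimal Weierstrass data of $E$.

\begin{lemma}\label{dominate.lem}
Let $X\dashrightarrow B$ be a genus one fibration with Jacobian $E$.
Then there is an inclusion $K(E)\subset\cc(X)$ over $K$.
In particular, if $q(X)=0$, then the fibration is non-constant.
\end{lemma}

\begin{proof}
Let $G$ be a divisor of degree $\delta>0$ on the generic fibre.
The map $p\mapsto[\delta p-G]$ is a non-constant $K$-morphism from the generic fibre to $E$.
If $E$ is constant, it follows that $X$ dominates a complex elliptic curve.
\end{proof}

\subsection{Varieties with nef anticanonical class}
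For varieties with canonical singularities and $K_X\equiv 0$, the next statement follows from Miyaoka's generic semipositivity theorem~\cite{Miy87}.

\begin{theorem}\cite{Ou23}\label{ou.thm}
Let $X$ be a $\qq$-factorial projective klt variety with $-K_X$ nef, and let $C$ be a complete intersection curve of very ample divisors.
Then $c_1(\mathcal Q)\cdot C\geq 0$ for every torsion-free quotient $\mathcal Q$ of $T_X$.
\end{theorem}

\begin{theorem}\cite{Zha05}\label{zhang.thm}
Let $X$ be a projective klt variety with $-K_X$ nef.
Then the Albanese map of a resolution of $X$ is surjective.
In particular, $q(X)\leq\dim X$.
\end{theorem}

The following definition is a variant of the notion of product type used in~\cite{DCS21}.

\begin{definition}\label{product.def}
Let $X$ be a normal projective variety.
A genus one fibration $X\dashrightarrow B$ with Jacobian $E$ is \emph{of product type} if there is a finite surjective morphism $X'\to X$ from a normal variety, \'etale in codimension one, such that $E$ becomes constant over $\cc(X')$.
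\end{definition}

\begin{lemma}\label{product.lem}
In the situation of Definition~\ref{product.def}, $q(X')\geq 1$.
If the fibration is non-constant, then $\rk\MW(X/B)\leq 2q(X')-2$.
\end{lemma}

\begin{proof}
Let $E_0$ be a complex elliptic curve which is isomorphic to $E$ over $\cc(X')$.
Let $K'$ be the algebraic closure of $K$ in $\cc(X')$, and let $B'$ be a smooth projective model of $K'$.
The scheme of isomorphisms between two elliptic curves is finite, so $E$ and $E_0$ are isomorphic over $K'$.
By Lemma~\ref{dominate.lem}, $\cc(X')$ contains $K'(E)=\cc(B'\times E_0)$.
Hence $q(X')\geq q(B')+1$.

We have $E(K)\subset E_0(K')$, and $E_0(K')/E_0(\cc)\cong\Hom(\Alb B',E_0)$ has rank at most $2q(B')$.
Suppose that $E(K)\cap E_0(\cc)$ contains a point of infinite order.
Normalize the equations of $E$ and $E_0$ at a suitable multiple of this point.
They coincide by Lemma~\ref{normal.lem}, so the fibration is constant.
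Otherwise $E(K)\cap E_0(\cc)$ is torsion, and the bound follows.
\end{proof}

\section{Bend and break for Weierstrass models}\label{bb.sec}

In this section we prove Theorem~\ref{bb.thm}.
In the two lemmas below, $k$ is an algebraically closed field of characteristic different from $2$ and $3$, $C$ is a smooth projective curve over $k$, and $Z$ is a smooth projective variety over $k$.
We fix distinct points $p_1,\dots,p_m\in C$ and points $z_1,\dots,z_m\in Z$.

The first lemma is a form of the simultaneous breaking of~\cite{JLR25}.
We include a proof, since we need to know the shape of the degeneration.

\begin{lemma}\label{break.lem}
Let $T\subset\Hom(C,Z)$ be a subvariety of dimension at least $m$ whose members send $p_i$ to $z_i$ for all $i$.
Then there exist
\begin{enumerate}
\item a complete discrete valuation ring $A\supset k$ with algebraically closed residue field $k'$,
\item a morphism $\mathcal C\to C_A$ which is a composition of blow-ups, each centred at a smooth point of the special fibre, and
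\item an $A$-morphism $u\colon\mathcal C\to Z_A$ whose generic fibre is a base change of the generic member of $T$,
\end{enumerate}
with the following property.
For every $i$, there is an exceptional curve $R_i\cong\pp^1_{k'}$ over the closed point $\bar p_i$ of $\{p_i\}\times\Spec A$ such that $u(R_i)$ is a curve through $z_i$.
\end{lemma}

\begin{proof}
Choose a uniformizer $t_i$ at $p_i$ and regular parameters at $z_i$.
Pull these parameters back by the universal morphism and expand them in powers of $t_i$.
Let $\Sigma_i\subset\oo(T)$ be the set of all the coefficients.

A morphism $C\to Z$ is determined by its formal germ at $p_i$, so $\Sigma_i$ separates the closed points of $T$.
As $T\times T$ is Noetherian, a finite subset of $\Sigma_i$ already does so.
Hence $k(\Sigma_i)$ has transcendence degree $\dim T\geq m$.
We can therefore choose successively $\sigma_1\in\Sigma_1,\dots,\sigma_m\in\Sigma_m$ algebraically independent over $k$.

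Complete the $\sigma_i$ to a transcendence basis of $k(T)$.
Minus the total degree in this basis is a discrete valuation on the field that it generates.
Extend it to a discrete valuation $v$ of $k(T)$, and embed the valuation ring of $v$, by a local homomorphism, in a complete discrete valuation ring $A$ with algebraically closed residue field.
Then
\begin{equation}\label{poles}
\sigma_i\notin A\qquad\text{for all } i .
\end{equation}

The generic member of $T$ gives a rational map $C_A\dashrightarrow Z_A$.
By semistable reduction, see~\cite{Liu06}, after a finite extension of $A$ its graph is dominated by a regular model $\mathcal C$ with reduced nodal special fibre.
Property~\eqref{poles} is preserved.
The birational morphism of regular surfaces $\mathcal C\to C_A$ is a composition of blow-ups of closed points.
Each centre is a smooth point of the special fibre, since blowing up a node creates a component of multiplicity two.

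Let $\Gamma_i\subset\mathcal C$ be the fibre over $\bar p_i$.
It is connected, and its image contains $z_i$, because it meets the strict transform of $\{p_i\}\times\Spec A$.
Suppose that $u(\Gamma_i)=\{z_i\}$.
Then the pullbacks of the parameters at $z_i$ are regular along $\Gamma_i$.
By normality they belong to $\oo_{C_A,\bar p_i}\subset A[[t_i]]$, which contradicts~\eqref{poles}.
So $u(\Gamma_i)$ is a connected curve containing $z_i$, and we take for $R_i$ a non-contracted component of $\Gamma_i$ whose image contains $z_i$.
\end{proof}

The next lemma takes the place of the nefness of $L$.

\begin{lemma}\label{count.lem}
In the situation of Lemma~\ref{break.lem}, let $(L,f,g)$ be Weierstrass data on $Z$ whose discriminant contains none of the $z_i$.
Let $\ell$ be the degree of $L$ on the members of $T$.
Then there are non-negative integers $\delta_1,\dots,\delta_m$ such that
\[
\sum_{i=1}^m\delta_i\leq 12\ell
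\qquad\text{and}\qquad
\chi(u|_{R_i})\leq\lceil\delta_i/12\rceil\quad\text{for all } i .
\]
\end{lemma}

\begin{proof}
Let $\mathcal C_i$ be the surface in the sequence of blow-ups on which $R_i$ first appears.
On $\mathcal C_i$, the curve $R_i$ meets the rest of the special fibre in one point.
Let $R_i^\circ\cong\Spec k'[w]$ be the complement of that point.

The morphism $\mathcal C\to\mathcal C_i$ is an isomorphism over the complement of finitely many closed points, and $\mathcal C_i$ is regular.
So $u^*\oo_Z(L)$ extends from this complement to a line bundle $\mathcal M_i$ on $\mathcal C_i$, and $u^*f$, $u^*g$ extend to sections of $\mathcal M_i^{4}$, $\mathcal M_i^{6}$.
After trivializing $\mathcal M_i$ on $R_i^\circ$, these sections restrict to polynomials $a_i,b_i\in k'[w]$.
Nothing has changed at the generic point of $R_i$.
Hence $y^2=x^3+a_ix+b_i$ is an equation for the elliptic curve attached to $u|_{R_i}$.

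Choose $\beta\in k$ general, so that for every $i$ the polynomial $a_i^3+\beta b_i^2$ is non-zero, of degree $\max\{3\deg a_i,\,2\deg b_i\}$.
The section $u^*(f^3+\beta g^2)$ cuts out an effective divisor of degree $12\ell$ on the generic fibre of $C_A$.
Let $\delta_i$ be the degree of the part of this divisor which specializes to $\bar p_i$.
Then $\sum\delta_i\leq 12\ell$.

Consider the zero divisor of the corresponding section of $\mathcal M_i^{12}$.
It does not contain $R_i$, and no other vertical curve meets $R_i^\circ$.
So its components which meet $R_i^\circ$ are horizontal and specialize to $\bar p_i$.
Their intersection number with the whole special fibre is at most $\delta_i$.
Therefore $\deg(a_i^3+\beta b_i^2)\leq\delta_i$.
This gives $\deg a_i\leq\delta_i/3$ and $\deg b_i\leq\delta_i/2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bb.thm}]
Set $e=-K_Z\cdot C$, $h=H\cdot C$ and $\epsilon=e/(2(d+1)h)$.
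Condition (3) reads $\epsilon\deg\rho^*H\leq 12c+1$.
As in~\cite{Mor79, MM86}, we first work in positive characteristic.

\medskip
\noindent{\bf Step 1.} \emph{The statement holds over an algebraically closed field $k$ of characteristic at least $5$.}

Let $\gamma$ be the genus of $C$.
Compose $\nu$ with a $k$-linear iterate $C'\to C$ of Frobenius, of large degree $N$, to get $\nu'\colon C'\to Z$.
The curve $C'$ has genus $\gamma$. Set
\[
m=\left\lfloor\frac{Ne+d(1-\gamma)}{d+1}\right\rfloor ,
\]
and choose distinct points $p_1,\dots,p_m\in C'$ with $z_i:=\nu'(p_i)\notin V$.
By~\cite[Theorem~II.1.7]{Kol96}, the scheme of morphisms $C'\to Z$ sending each $p_i$ to $z_i$ has a component $T$ through $\nu'$ with
\[
\dim T\geq Ne+d(1-\gamma)-dm\geq m .
\]
Apply Lemmas~\ref{break.lem} and~\ref{count.lem} to $T$, with its reduced structure.
As $H$ is nef, $\sum_i u^*H\cdot R_i\leq Nh$. Hence
\[
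\frac1m\sum_{i=1}^m\big(\delta_i+\epsilon\,u^*H\cdot R_i\big)\leq\frac Nm\big(12\,L\cdot C+\epsilon h\big).
\]
As $N\to\infty$, the ratio $N/m$ tends to $(d+1)/e$, so the right-hand side has limit at most $12c+\frac12$.
For large $N$ there is thus an index $i$ with
\[
\delta_i+\epsilon\,u^*H\cdot R_i<12c+1 .
\]
Since $\delta_i$ is an integer, $\delta_i\leq 12c$.
The image of $\rho=u|_{R_i}$ contains $z_i\notin V$.
So $\rho$ satisfies (1)--(3), and it is defined over an algebraically closed extension $k'$ of $k$.
The constructibility proved in the next step then gives such a curve over $k$.

\medskip
\noindent{\bf Step 2.} \emph{Conditions {\rm (1)--(3)} are constructible in families.}

The non-constant morphisms satisfying (1) and (3) are parametrized by a scheme of finite type.
Locally on it, $\ell=\deg\rho^*L$ is constant, and $\rho^*f$, $\rho^*g$ are given by polynomials $f_\rho,g_\rho$ in $w$ of degree at most $4\ell$ and $6\ell$.
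Condition (2) says that there are polynomials $a,b$ of degree at most $4c$ and $6c$, and non-zero polynomials $h_1,h_2$, such that
\[
h_1^4f_\rho=h_2^4\,a,\qquad h_1^6g_\rho=h_2^6\,b .
\]
We may take $h_1$ and $h_2$ coprime.
Then $h_1^{12}$ divides $4a^3+27b^2$ and $h_2^{12}$ divides $4f_\rho^3+27g_\rho^2$.
So it is enough to allow $\deg h_1\leq c$ and $\deg h_2\leq\ell$, and Chevalley's theorem applies.

\medskip
\noindent{\bf Step 3.} \emph{Conclusion of the proof.}

Spread out all the data over a finitely generated $\mathbb Z[1/6]$-algebra $\Lambda\subset\cc$, so that the hypotheses hold on every geometric fibre.
By Step~2, the set of points of $\Spec\Lambda$ over which a curve satisfying (1)--(3) exists is constructible.
By Step~1, it contains all closed points.
Hence it contains the generic point, and the required curve exists over $\cc$.
\end{proof}

\section{Families of elliptic surfaces}\label{hodge.sec}

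In this section we prove Theorem~\ref{hodge.thm}.
The point is that, by adjunction, a vector field with values in $K_S$ is tangent to every section of an elliptic surface $S$ over $\pp^1$.

\begin{proof}[Proof of Theorem~\ref{hodge.thm}]
We keep the notation of \S~\ref{field.sec}.

\medskip
\noindent{\bf Step 1.} \emph{We construct a family of elliptic surfaces over a base of dimension $d-1$.}

At a general point of $\pp^1\times M$, the differential of the map to $Z$ is surjective and does not vanish in the direction of $\pp^1$.
So there is a smooth locally closed subvariety $T\subset M$ of dimension $d-1$ such that $Y:=\pp^1\times T\to Z$ is dominant.
Then $\cc(Y)$ is a finite extension of $K_0$.

Take the relatively minimal model of $E_{\cc(Y)}$ over $\pp^1_{\cc(T)}$ and spread it out.
After shrinking $T$, we obtain
\[
\mathcal S\xrightarrow{\ \varphi\ }Y\longrightarrow T ,
\]
where $\mathcal S\to T$ is smooth and projective, and its fibre over $t$ is the relatively minimal elliptic surface attached to the curve $\rho_t$.
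We may also assume that the origin and $P_1,\dots,P_s$ extend to sections $\mathcal P_0,\mathcal P_1,\dots,\mathcal P_s$ of $\varphi$.

There is a dense open subset $U\subset Y$ with the following properties:
\begin{enumerate}
\item[(a)] the functions $f,g,x(P_i),y(P_i)$ are regular on $U$, and $x(P_1)$ and $4f^3+27g^2$ are invertible;
\item[(b)] over $U$, the morphism $\varphi$ is the family $y^2=x^3+fx+g$;
\item[(c)] the differentials of $f,g,x(P_i),y(P_i)$ span the cotangent space of $Y$ at every point of $U$.
\end{enumerate}
Property (c) can be achieved because these functions generate $K_0$ and $\cc(Y)$ is algebraic over $K_0$.

Fix a very general point $t\in T$, and let $S$ be the fibre of $\mathcal S$ over $t$.
Then $\pp^1\times\{t\}$ meets $U$.
Since $E(K)$ is countable, $P_1,\dots,P_r$ restrict to independent sections of $S$.

Suppose that $\chi=0$.
Then $S$ is the product of $\pp^1$ and an elliptic curve, and all of its sections are constant.
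By Lemma~\ref{normal.lem}, the functions $f,g,x(P_i),y(P_i)$ are constant on $U\cap(\pp^1\times\{t\})$, which contradicts (c).
Hence $\chi\geq 1$.

\medskip
\noindent{\bf Step 2.} \emph{Every $v\in H^0(S,T_{\mathcal S}|_S\otimes K_S)$ satisfies $d\varphi(v)=0$.}

Let $0\leq i\leq s$.
The divisor $\mathcal P_i$ meets $S$ transversally along a curve $\Gamma\cong\pp^1$, so $N_{\mathcal P_i/\mathcal S}|_\Gamma=N_{\Gamma/S}$.
The component of $v|_\Gamma$ normal to $\mathcal P_i$ is therefore a section of
\[
N_{\Gamma/S}\otimes K_S|_\Gamma\cong K_\Gamma\cong\oo_{\pp^1}(-2),
\]
and it vanishes.
Thus $v$ is tangent to all the $\mathcal P_i$.

Let $b\in U\cap(\pp^1\times\{t\})$ and $E_b=\varphi^{-1}(b)$.
The bundle $K_S$ is trivial on $E_b$, so we can view $v|_{E_b}$ as a section of $T_{\mathcal S}|_{E_b}$.
As $E_b$ is proper and connected, $d\varphi(v)$ is a constant vector $\tau\in T_bY$ along it.
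Regard $\tau$ as a morphism $I=\Spec\cc[\varepsilon]/(\varepsilon^2)\to Y$.
Then $v|_{E_b}$ defines an isomorphism
\[
E_b\times I\longrightarrow\mathcal S\times_YI
\]
over $I$.
Since $v$ is tangent to $\mathcal P_i$, this isomorphism carries the constant section through $\mathcal P_i(b)$ to the restriction of $\mathcal P_i$.

Both sides have equations normalized at $P_1$, by (a) and (b).
By Lemma~\ref{normal.lem}, their coefficients agree, and so do the coordinates of all the $P_i$.
In other words, $\tau$ annihilates $f,g,x(P_i),y(P_i)$.
By (c), $\tau=0$.
So $d\varphi(v)$ vanishes on a dense open subset of $S$, and hence everywhere.

\medskip
\noindent{\bf Step 3.} \emph{Conclusion of the proof.}

Tensor the sequence
\[
0\to T_S\to T_{\mathcal S}|_S\to T_tT\otimes\oo_S\to 0
\]
with $K_S$, and use $T_S\otimes K_S\cong\Omega^1_S$.
The connecting homomorphism is
\[
\partial\colon T_tT\otimes H^0(S,K_S)\longrightarrow H^1(S,\Omega^1_S),\qquad
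\partial(\xi\otimes\omega)=\kappa(\xi)\cdot\omega ,
\]
where $\kappa\colon T_tT\to H^1(S,T_S)$ is the Kodaira--Spencer map.
The kernel of $\partial$ is the image of $H^0(S,T_{\mathcal S}|_S\otimes K_S)$.
This image is zero by Step~2, because $\mathcal S\to T$ factors through $\varphi$.
By~\eqref{hodge.numbers}, the image of $\partial$ has dimension $(d-1)(\chi-1)$.

Let $\alpha\in H^1(S,\Omega^1_S)$ be the class of a line bundle which extends to $\mathcal S$.
Then $\alpha$ lifts to $H^1(S,\Omega^1_{\mathcal S}|_S)$, so $\kappa(\xi)\cdot\alpha=0$ in $H^2(S,\oo_S)$ for all $\xi$.
It follows that
\[
\alpha\cdot\partial(\xi\otimes\omega)=\pm\,(\kappa(\xi)\cdot\alpha)\cdot\omega=0\quad\text{in } H^2(S,K_S).
\]
This applies to the classes of a fibre and of $\mathcal P_0,\dots,\mathcal P_r$, which span a subspace of dimension $r+2$.
The intersection form on $H^{1,1}(S)$ is non-degenerate, so
\[
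(r+2)+(d-1)(\chi-1)\leq h^{1,1}(S)=10\chi. \qedhere
\]
\end{proof}

\section{Proof of the Theorems}\label{proofs.sec}

\begin{proof}[Proof of Theorem~\ref{main}]
The fibration is non-constant: in case (1) by Lemma~\ref{dominate.lem}, and in case (2) because a constant fibration is of product type.
We may assume that its rank $r$ is positive.

Let $K_0$ be the field of \S~\ref{field.sec}.
Let $Z$ be a smooth projective model of $K_0$, of dimension $d$, on which the minimal discriminant $D\sim 12L$ has simple normal crossing support.
Let $\widetilde W$ be a resolution of the Weierstrass model, with projection $\tilde\pi\colon\widetilde W\to Z$.
By Theorem~\ref{nakayama.thm},
\begin{equation}\label{canonical.eq}
K_{\widetilde W}\sim\tilde\pi^*(K_Z+L)+G,\qquad G\geq 0 .
\end{equation}
Lemma~\ref{dominate.lem} gives inclusions $K_0(E)\subset K(E)\subset\cc(X)$, and hence a dominant rational map $\psi\colon X\dashrightarrow\widetilde W$.

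\medskip
\noindent{\bf Step 1.} \emph{There is a dominant family of curves $C\to Z$ such that}
\begin{equation}\label{curves.eq}
K_Z\cdot C<0\qquad\text{and}\qquad L\cdot C\leq -K_Z\cdot C .
\end{equation}

In case (1), the variety $\widetilde W$ is rationally connected.
Let $C$ be a general member of a dominant family of free rational curves on it.
Then $K_{\widetilde W}\cdot C<0$, while $G\cdot C\geq 0$ and $\tilde\pi^*D\cdot C\geq 0$.
By~\eqref{canonical.eq}, the composition $C\to Z$ satisfies $0\leq L\cdot C<-K_Z\cdot C$.

In case (2), we replace $X$ by a small $\qq$-factorialization,~\cite{BCHM10}, which preserves the hypotheses.
Let $X^\circ\subset X$ be a smooth open subset, with complement of codimension at least two, on which $\psi$ is a morphism.
Let $C\subset X^\circ$ be a general complete intersection curve of very ample divisors.
The image of $d\psi$ is a subsheaf of full rank of $\psi^*T_{\widetilde W}$, and it is the restriction to $X^\circ$ of a torsion-free quotient $\mathcal Q$ of $T_X$.
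By Theorem~\ref{ou.thm},
\[
-\psi^*K_{\widetilde W}\cdot C\geq c_1(\mathcal Q)\cdot C\geq 0 .
\]
By~\eqref{canonical.eq}, the composition $C\to Z$ satisfies $(K_Z+L)\cdot C\leq 0$.

It remains to see that $L\cdot C>0$.
If not, the effective divisor $(\tilde\pi\circ\psi)^*D$ has degree zero on $C$, and so it is zero.
The Weierstrass model then pulls back to a smooth family of elliptic curves over $X^\circ$.
Its $j$-invariant is a regular function on $X^\circ$, hence a constant.
The family thus becomes trivial on a connected finite \'etale cover of $X^\circ$.
Normalizing $X$ in this cover, we find that the fibration is of product type, a contradiction.

\medskip
\noindent{\bf Step 2.} \emph{There is a dominant family of rational curves on $Z$ of height $\chi\leq d+1$.}

By~\eqref{curves.eq}, Theorem~\ref{bb.thm} applies to the curves $C$ with $c=d+1$.
The degree bound in its conclusion (3) is the same for all of them.
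Let $\mathcal H$ be the set of non-constant morphisms $\pp^1\to Z$ which satisfy this bound, whose image is not contained in $D$, and whose height is at most $d+1$.
By Step~2 of the proof of Theorem~\ref{bb.thm}, $\mathcal H$ is a finite union of locally closed subvarieties of $\Hom(\pp^1,Z)$, on each of which the height is constant.

Suppose that all members of $\mathcal H$ lie in a proper closed subset $V\supset D$.
A general curve $C$ from Step~1 is not mapped into $V$, and Theorem~\ref{bb.thm} gives a contradiction.
So one of these subvarieties parametrizes a dominant family.

\medskip
\noindent{\bf Step 3.} \emph{Conclusion of the proof.}

By Theorem~\ref{hodge.thm}, we have $1\leq\chi\leq d+1$ and
\[
r\leq 8+(11-d)(\chi-1).
\]
If $d\geq 11$, then $r\leq 8$, and~\eqref{d.bound} gives $d\leq 9$, which is absurd.
Hence $d\leq 10$ and $r\leq 8+d(11-d)$.
As $1\leq d\leq n-1$, we conclude that $r\leq R(n)$.
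\end{proof}

\begin{proof}[Proof of Theorem~\ref{cy.thm}]
Since $X$ is smooth and simply connected, purity of the branch locus shows that any cover $X'\to X$ as in Definition~\ref{product.def} is an isomorphism.
As $q(X)=0$, Lemma~\ref{product.lem} shows that the fibration is not of product type.
So Theorem~\ref{main} applies.
\end{proof}

\section{Proof of the Corollaries}\label{cor.sec}

\begin{proof}[Proof of Corollary~\ref{linear.cor}]
If the fibration is not of product type, the rank is at most $R(n)$ by Theorem~\ref{main}.
Otherwise, let $X'\to X$ be as in Definition~\ref{product.def}.
Then $X'$ is klt and $-K_{X'}$ is nef, so $q(X')\leq n$ by Theorem~\ref{zhang.thm}.
By Lemma~\ref{product.lem}, the rank is at most $2n-2$.
The comparison with $10n-2$ follows from the values of $R(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite.cor}]
By Theorems~\ref{cy.thm} and~\ref{main}, the group $E(K)$ is finitely generated of rank at most $38$.
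It remains to bound its torsion.

Suppose that $j(E)$ is non-constant.
A point of order $N$ gives a dominant map from $B$ to the modular curve $X_1(N)$.
This curve is rational, because $q(X)=0$, and so $N\leq 12$.
The torsion subgroup has at most two generators, hence order at most $144$.

Suppose that $j(E)$ is constant.
Then $E$ is the twist of a complex elliptic curve $E_0$ by a homomorphism from the absolute Galois group of $K$ to $\mathrm{Aut}(E_0,0)$.
This homomorphism is non-trivial by Lemma~\ref{dominate.lem}.
The torsion points of $E(K)$ correspond to points of $E_0(\cc)$ fixed by its image, and there are at most four of them.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~M\textsuperscript{c}Kernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BDCS24]{BDCS24} C.~Birkar, G.~Di~Cerbo and R.~Svaldi, \textit{Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. 128 (2024), 463--519.

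\bibitem[Cox82]{Cox82} D.~Cox, \textit{Mordell--Weil groups of elliptic curves over $\mathbb C(t)$ with $p_g=0$ or $1$}, Duke Math. J. 49 (1982), 677--689.

\bibitem[Cox90]{Cox90} D.~Cox, \textit{The Noether--Lefschetz locus of regular elliptic surfaces with section and $p_g\geq 2$}, Amer. J. Math. 112 (1990), 289--329.

\bibitem[DCS21]{DCS21} G.~Di~Cerbo and R.~Svaldi, \textit{Birational boundedness of low-dimensional elliptic Calabi--Yau varieties with a section}, Compos. Math. 157 (2021), 1766--1806.

\bibitem[EFG$^+$25]{EFG25} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi, \textit{Boundedness of some fibered K-trivial varieties}, 2025, arXiv:2507.00973.

\bibitem[GMP$^+$26]{GMP26} A.~Grassi, R.~Miranda, K.~Paranjape, V.~Srinivas and T.~Weigand, \textit{Bounds on the Mordell--Weil rank of elliptic fibrations}, 2026, arXiv:2603.24666.

\bibitem[Gro94]{Gro94} M.~Gross, \textit{A finiteness theorem for elliptic Calabi--Yau threefolds}, Duke Math. J. 74 (1994), 271--299.

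\bibitem[JLR25]{JLR25} E.~Jovanovic, B.~Lehmann and E.~Riedl, \textit{Optimal bounds in Bend-and-Break}, preprint, 2025.

\bibitem[KM85]{KM85} N.~Katz and B.~Mazur, \textit{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108, Princeton University Press, 1985.

\bibitem[Klo07]{Klo07} R.~Kloosterman, \textit{Higher Noether--Lefschetz loci of elliptic surfaces}, J. Differential Geom. 76 (2007), 293--316.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \textit{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) 32, Springer, 1996.

\bibitem[LN59]{LN59} S.~Lang and A.~N\'eron, \textit{Rational points of abelian varieties over function fields}, Amer. J. Math. 81 (1959), 95--118.

\bibitem[LW19]{LW19} S.-J.~Lee and T.~Weigand, \textit{Swampland bounds on the Abelian gauge sector}, Phys. Rev. D 100 (2019), 026015.

\bibitem[Liu06]{Liu06} Q.~Liu, \textit{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006), 101--118.

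\bibitem[Miy87]{Miy87} Y.~Miyaoka, \textit{Deformations of a morphism along a foliation and applications}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Part 1 (1987), 245--268.

\bibitem[MM86]{MM86} Y.~Miyaoka and S.~Mori, \textit{A numerical criterion for uniruledness}, Ann. of Math. (2) 124 (1986), 65--69.

\bibitem[Mor79]{Mor79} S.~Mori, \textit{Projective manifolds with ample tangent bundles}, Ann. of Math. (2) 110 (1979), 593--606.

\bibitem[Nak88]{Nak88} N.~Nakayama, \textit{On Weierstrass models}, Algebraic geometry and commutative algebra, Vol.~II, Kinokuniya, Tokyo, 1988, 405--431.

\bibitem[Ou23]{Ou23} W.~Ou, \textit{On generic nefness of tangent sheaves}, Math. Z. 304 (2023), Paper No.~58.

\bibitem[SS19]{SS19} M.~Sch\"utt and T.~Shioda, \textit{Mordell--Weil lattices}, Ergeb. Math. Grenzgeb. (3) 70, Springer, 2019.

\bibitem[Zha05]{Zha05} Q.~Zhang, \textit{On projective varieties with nef anticanonical divisors}, Math. Ann. 332 (2005), 697--703.

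\end{thebibliography}
\end{document}
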